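\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\bK}{\mathbf K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title[Isomorphism classes in a spectral class]{The number of isomorphism classes in a spectral class}
\author{Claude}
\date{Autonomous unpublished manuscript}

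\begin{abstract}
An old conjecture in ergodic theory, recorded by Kanigowski and Lema\'nczyk, says that an ergodic system is either determined by its Koopman operator or shares that operator with uncountably many non-isomorphic systems. We disprove this conjecture. For every $q$ with $1\leq q\leq\aleph_0$ we construct a weakly mixing transformation whose spectral class consists of exactly $q$ isomorphism classes.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{system} we mean an invertible measure preserving transformation $T$ of a standard probability space $(X,\mu)$. Its \emph{Koopman operator} is the unitary $U_Tf=f\circ T$ on the complex Hilbert space $L^2(X,\mu)$. Two systems are \emph{spectrally isomorphic} if their Koopman operators are unitarily equivalent. The systems spectrally isomorphic to $T$ form the \emph{spectral class} of $T$, and we write $\mathfrak n(T)$ for the number of isomorphism classes that it contains. When $\mathfrak n(T)=1$, the system is called \emph{spectrally determined}.

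Ergodic systems with discrete spectrum are spectrally determined, by Halmos and von Neumann \cite{hvn}, and so are the Gaussian--Kronecker systems, by Foia\c s and Str\u atil\u a \cite{fs}. At the other extreme, all Bernoulli shifts are spectrally isomorphic, and entropy shows that $\mathfrak n(T)=2^{\aleph_0}$ for them. The survey \cite[\S2.2]{kl} records as an old conjecture that nothing lies in between: for ergodic $T$, either $\mathfrak n(T)=1$ or $\mathfrak n(T)$ is uncountable. We show that, on the contrary, every intermediate value occurs.

\begin{theorem}\label{main1}
For every cardinal $q$ with $1\leq q\leq\aleph_0$ there is a weakly mixing system $T$ such that $\mathfrak n(T)=q$.
\end{theorem}

Spectrally isomorphic systems that are not isomorphic have long been known. The difficulty is the upper bound, for which one has to find \emph{all} systems with a given Koopman operator. We do this for the following family.

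A compact subset $B$ of the unit circle $\T$ is a \emph{Kronecker set} if the functions $z^n$, $n\in\Z$, are uniformly dense in $C(B,\T)$. Throughout the paper $B$ is a fixed Kronecker set that is homeomorphic to the Cantor set and lies in the upper half circle (see \cite[5.2.2]{rudin}). We also fix a continuous probability measure $\sigma$ on $B$ and a partition of $B$ into Borel sets $B_j$, $j\in\N$, of positive measure.

A \emph{marked group} $\bK=(K,(V_j)_{j\in\N})$ is a compact group $K$ with a sequence of non-zero finite dimensional unitary representations whose kernels have trivial intersection. Two marked groups are \emph{isomorphic} if there is an isomorphism $\theta:K\to K'$ of topological groups with $V_j'\circ\theta\simeq V_j$ for all $j$. The \emph{law} of $\bK$ is the distribution of $(\tr V_j(k))_{j\in\N}$ when $k$ is distributed by Haar measure. Multiplication by $z$ on
$$
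\bigoplus_{j\in\N}V_j\otimes L^2(B_j,\sigma)
$$
defines a Gaussian system on which $K$ acts by automorphisms. We let $T_\bK$ be the factor of $K$-invariant sets, which is weakly mixing.

\begin{theorem}\label{main2}
Let $\bK$ be a marked group.

(a) A system is spectrally isomorphic to $T_\bK$ if and only if it is isomorphic to $T_{\bK'}$ for some marked group $\bK'$ with the same law as $\bK$.

(b) $T_\bK$ and $T_{\bK'}$ are isomorphic if and only if $\bK$ and $\bK'$ are isomorphic.
\end{theorem}

Lemma \ref{l.factor} uses a tool from the proof by Hjorth and T\"ornquist \cite{ht} that unitary equivalence of representations is Borel. They work in the weakly compact set of all contractive intertwiners, ask only for intertwiners that behave well on finitely many vectors at a time, and then recover a unitary by polar decomposition and exhaustion. Our use of joinings resembles their use of contractive intertwiners. To make $T$ a factor of a Gaussian system, it is enough that each non-zero vector is detected by some joining with a Gaussian system (Lemma \ref{l.assemble}). The main step is to show that an undetected vector forces the spectral multiplicities to grow faster than exponentially. Weak compactness and the positive operators $W^*W$ then turn the contractive intertwiners that fix a factor into a compact group of unitaries (Lemma \ref{l.factor}).

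The closest earlier work is that of Thouvenot \cite{thouvenot} and of Lema\'nczyk, Parreau and Thouvenot \cite{lpt} on factors and joinings of Gaussian systems. The conclusions of Lemmas \ref{l.factor} and \ref{l.iso}, and hence Theorem \ref{main2}(b), belong to that theory; we prove them in the form we need. Lemma \ref{l.assemble} uses a known device, see \cite{lpt,lrr}. That different groups can have invariants of the same dimensions is familiar from \cite{sunada,lp}. Exponential growth plays a part here like the one it plays in Deligne's theorem on tensor categories \cite{deligne}, and the use of tuples that meet in at most one point is borrowed from weak hypergraph regularity \cite{knrs}.

Section 2 collects what we need about Kronecker sets, Gaussian systems and their intertwiners. In Section 3 we prove Theorem \ref{main2}, deduce Theorem \ref{main1} by counting marked groups, and discuss the remaining values of $\mathfrak n(T)$.

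\section{Preliminaries}

All Hilbert spaces are separable. We refer to \cite{cfs,glasner} for spectral theory and joinings. We will use repeatedly that almost every ergodic component of a joining of countably many ergodic systems is a joining of the same systems.

\subsection{Spectra over a Kronecker set}
Suppose that $x_1^{m_1}\cdots x_n^{m_n}=1$ for distinct $x_i\in B$. Then $\prod_i g(x_i)^{m_i}=1$ for all $g\in C(B,\T)$, and so all $m_i$ are $0$. Thus $B$ is independent. For $\varepsilon\in\{\pm1\}^n$ put $\iota_\varepsilon(x_1,\dots,x_n)=\prod_ix_i^{\varepsilon_i}$, and let
$$
\Sigma=\{\iota_\varepsilon(x_1,\dots,x_n): n\geq0,\ \varepsilon\in\{\pm1\}^n,\ x_1,\dots,x_n\in B\text{ distinct}\}.
$$
This is a $\sigma$-compact set containing $1$. By independence, each $s\in\Sigma$ determines its \emph{support} $\supp(s)=\{x_1,\dots,x_n\}$ and the signs attached to these points. For clopen $D\subseteq B$, let $s_D$ be the product of those factors $x_i^{\varepsilon_i}$ with $x_i\in D$.

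If $\rho$ is a continuous finite measure on $B$, we let $\tilde\rho$ be a finite measure equivalent to the sum of all the images $(\iota_\varepsilon)_*\rho^n$, $n\geq 0$. It is concentrated on $\Sigma$.

\begin{definition}
A \emph{$B$-system} is a system all of whose spectral measures are concentrated on $\Sigma$.
\end{definition}

\begin{lemma}\label{l.local}
Let $T$ be a $B$-system on $(Y,\nu)$ and let $D\subseteq B$ be clopen.

(a) There is a $B$-system $T_D$ on $(Y,\nu)$, commuting with $T$, whose Koopman operator is the function $s\mapsto s_D$ of $U_T$.

(b) Let $\cF_D$ be the $\sigma$-algebra of $T_{B\setminus D}$-invariant sets. Then $L^2(\cF_D)$ is the spectral subspace of $U_T$ for $\{s:\supp(s)\subseteq D\}$, and $T_D=T$ on $\cF_D$.

(c) If $T$ is ergodic and $D_1,\dots,D_k$ are disjoint clopen sets, then $\cF_{D_1},\dots,\cF_{D_k}$ are independent.

(d) If the spectral measure of $f\in L^2(\nu)$ is concentrated on a Borel set $Z$, then the same holds in almost every ergodic component of $T$. Almost every ergodic component has no eigenvalue other than $1$.
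\end{lemma}

\begin{proof}
(a) Choose $n_k$ such that $z^{n_k}$ tends uniformly to $z$ on $D$ and to $1$ on $B\setminus D$. Then $s^{n_k}\to s_D$ for all $s\in\Sigma$, so $U_T^{n_k}$ converges strongly to the stated unitary. Koopman operators form a closed subgroup of the unitary group, and $s_D\in\Sigma$.

(b) The conditions $s_{B\setminus D}=1$, $\supp(s)\subseteq D$ and $s_D=s$ are equivalent.

(c) By (b), the product of the conditional expectations onto $\cF_{D_1}$ and $\cF_{D_2}$ is the projection onto the invariant functions, which are constant. This is the case $k=2$. Since $\cF_{D_1}\vee\cF_{D_2}\subseteq\cF_{D_1\cup D_2}$, the general case follows by induction.

(d) The spectral measure of $f$ is the integral of its spectral measures in the components, which gives the first assertion. Apply it to the indicator functions of a countable generating algebra to see that almost every component is a $B$-system. The eigenvalues of such a component form a group contained in $\Sigma$. But if $s\in\Sigma\setminus\{1\}$, then $s^2\notin\Sigma$ by independence.
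\end{proof}

\subsection{Gaussian systems and their intertwiners}
We rely on the following theorem, see \cite{fs} or \cite[Ch.~14, \S4]{cfs}.

\begin{theorem}[Foia\c s--Str\u atil\u a]\label{t.fs}
Let $T$ be ergodic, and let $f$ be a real $L^2$ function whose spectral measure is continuous and concentrated on $B\cup B^{-1}$. Then $(f\circ T^n)_{n\in\Z}$ is a centered Gaussian process.
\end{theorem}

For ergodic $T$, let $H(T)$ be the space of $L^2$ functions whose spectral measure is continuous and concentrated on $B$. By Theorem \ref{t.fs}, the real functions in $H(T)\oplus\overline{H(T)}$ form a Gaussian space. We call the factor that they generate the \emph{$B$-Gaussian factor} of $T$. An ergodic system is \emph{$B$-Gaussian} if it equals this factor; the one-point system is allowed.

We recall some standard facts, see \cite[Ch.~4]{janson}. If $T$ is $B$-Gaussian, $H=H(T)$ and $A=U_T|H$, then $L^2$ is identified with the symmetric Fock space
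$$
\Gamma(H)=\bigoplus_{m,n\geq0}H^{\odot m}\otimes\overline H^{\odot n}.
$$
For a contraction $W:H\to H'$ put $\Gamma(W)=\bigoplus W^{\odot m}\otimes\overline W^{\odot n}$. Then $U_T=\Gamma(A)$. Every unitary $A$ with continuous spectral type concentrated on $B$ arises in this way, from a weakly mixing $T$. The map $\Gamma$ preserves products and adjoints, and is continuous for the weak operator topologies. If $W$ is unitary, then $\Gamma(W)$ is induced by an isomorphism of probability spaces. If $p$ is a projection, then $\Gamma(p)$ is the conditional expectation onto the $\sigma$-algebra generated by $pH$.

As in \cite{ht}, we consider the weakly compact set of contractive intertwiners
$$
R^1_{A,A'}=\{W:H\to H' : \|W\|\leq1,\ WA=A'W\}.
$$

\begin{lemma}\label{l.joining}
An ergodic joining of countably many $B$-Gaussian systems is $B$-Gaussian. The Markov operator of an ergodic joining of two $B$-Gaussian systems is $\Gamma(W)$ for some $W\in R^1_{A,A'}$.
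\end{lemma}

\begin{proof}
Let $J$ be the joined system. The spaces $H(T)$ of the given systems lie in $H(J)$, and together they generate its $\sigma$-algebra. In the case of two systems, let $W$ be the restriction to $H$ of the orthogonal projection of $H(J)$ onto $H'$.
\end{proof}

For a factor $\cA$ of a $B$-Gaussian system, define
$$
S(\cA)=\{W\in R^1_{A,A}:\Gamma(W)f=f\text{ for all }f\in L^2(\cA)\}.
$$
This set is weakly compact and closed under products. It is also closed under adjoints, since a contraction and its adjoint have the same fixed vectors.

If $K$ is a compact group of unitaries of $H$ commuting with $A$, then the space $\Gamma(H)^K$ of $K$-fixed vectors is $L^2(\cA_K)$, where $\cA_K$ is the factor of $K$-invariant sets. We denote this factor system by $T(A,K)$.

\begin{lemma}\label{l.factor}
Let $\cA$ be a factor of a $B$-Gaussian system. There are a closed subspace $H_0\subseteq H$ reducing $A$ and a compact group $K$ of unitaries of $H_0$ commuting with $A|H_0$ such that $L^2(\cA)=\Gamma(H_0)^K$.
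\end{lemma}

\begin{proof}
Write $S=S(\cA)$, and decompose the relatively independent self-joining over $\cA$ into ergodic components. By Lemma \ref{l.joining}, the conditional expectation onto $\cA$ is an average $\int\Gamma(W_t)\,dt$ with $W_t\in R^1_{A,A}$. A vector fixed by an average of contractions is fixed by almost all of them, so by separability $W_t\in S$ for almost all $t$. Hence $L^2(\cA)$ is exactly the space of vectors fixed by $\Gamma(S)$.

For $W\in S$, the powers $(W^*W)^n$ converge strongly to the projection $p_W$ onto $\{\xi:\|W\xi\|=\|\xi\|\}$, so $p_W\in S$. If $p_1,p_2\in S$ are projections, then $p_1\wedge p_2=p_{p_1p_2}\in S$. The projections in $S$ are therefore directed downwards, and their limit $p$ is the least projection in $S$. Put $H_0=pH$.

Let $W\in S$. Since $p_{pWp}\geq p$, the operator $pWp$ is isometric on $H_0$, and in particular $Wp=pWp$. The same applies to $W^*$, so $pWp$ is unitary on $H_0$. Thus $K=pSp$ is a weakly compact group of unitaries of $H_0$. The weak and strong topologies agree on unitaries, so $K$ is a compact group. Finally, $Wp=pWp$ shows that a vector is fixed by $\Gamma(S)$ if and only if it lies in $\Gamma(H_0)^K$.
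\end{proof}

\begin{lemma}\label{l.iso}
$T(A,K)$ and $T(A',K')$ are isomorphic if and only if there is a unitary $W\in R^1_{A,A'}$ with $WKW^*=K'$.
\end{lemma}

\begin{proof}
We first show that $S=S(\cA_K)$ equals $K$. Identify $H\otimes\overline H$ with the Hilbert--Schmidt operators. The projection $p$ onto a finite dimensional $K$-invariant subspace is then a vector in $\Gamma(H)^K$, so $WpW^*=p$ for $W\in S$. Letting $p$ increase to $1$ gives $WW^*=1$. As $S$ is closed under adjoints, it is a compact group of unitaries.

Since $A$ commutes with $S$ and has no eigenvalues, every irreducible representation of $S$ that occurs in $H$ occurs infinitely often. So $\Gamma(H)$ contains a copy of each $H^{\otimes m}\otimes\overline H^{\otimes n}$, and therefore of every irreducible representation of $S$. If $K\neq S$, then $L^2(S/K)$ contains a non-trivial irreducible representation of $S$, and this has a non-zero $K$-fixed vector. We obtain a vector in $\Gamma(H)^K$ that is not fixed by $S$, which is absurd.

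Now let $\Phi:\Gamma(H)^K\to\Gamma(H')^{K'}$ be induced by an isomorphism of systems. A typical ergodic component of the relatively independent joining over $\Phi$ gives $W\in R^1_{A,A'}$ such that $\Gamma(W)$ extends $\Phi$ and $\Gamma(W^*)$ extends $\Phi^{-1}$. Then $W^*W\in S(\cA_K)=K$ is positive and unitary, so $W^*W=1$. Likewise $WW^*=1$. Thus $WKW^*=WS(\cA_K)W^*=S(\cA_{K'})=K'$. The converse is clear.
\end{proof}

\subsection{Multiplicities}
Let $A$ and $K$ be as above, and let $\rho$ be a measure of maximal spectral type for $A$. Decompose $H=\bigoplus_\alpha\alpha\otimes H_\alpha$, where $\alpha$ runs over the countably many irreducible representations of $K$. Then $A=\bigoplus_\alpha1\otimes A_\alpha$. Let $m_\alpha:B\to\{0,1,\dots,\infty\}$ be the multiplicity function of $A_\alpha$ with respect to $\rho$, and put $V_x=\bigoplus_\alpha m_\alpha(x)\alpha$. So $H=\int^\oplus V_x\,d\rho(x)$, with $A$ acting as multiplication by $x$ and $K$ acting fibrewise.

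\begin{lemma}\label{l.mult}
The maximal spectral type of $T(A,K)$ is absolutely continuous with respect to $\tilde\rho$. For $\tilde\rho$-almost every $s=x_1\cdots x_my_1^{-1}\cdots y_n^{-1}$, the multiplicity at $s$, which may be $0$, is
$$
\dim\bigl(V_{x_1}\otimes\cdots\otimes V_{x_m}\otimes\overline V_{y_1}\otimes\cdots\otimes\overline V_{y_n}\bigr)^K.
$$
\end{lemma}

\begin{proof}
Fix a Borel linear order on $B$. As $\rho$ is continuous, $H^{\odot m}\otimes\overline H^{\odot n}$ is the direct integral of the displayed tensor products, with respect to $\rho^{m+n}$, over the tuples of distinct points with $x_1<\dots<x_m$ and $y_1<\dots<y_n$. The group $K$ acts fibrewise, and $\Gamma(A)$ is multiplication by $s$. By independence, $s$ determines $m$, $n$ and the tuple.
\end{proof}

\section{The proof}

We derive Theorem \ref{main2} from the following criterion. Its hypothesis concerns only the Koopman operator.

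\begin{theorem}\label{t.growth}
Let $T$ be an ergodic system whose maximal spectral type is absolutely continuous with respect to $\tilde\sigma$. Suppose that there is a Borel function $d:B\to\N$ such that the multiplicity of $U_T$ at almost every $s$ is at most $\prod_{x\in\supp(s)}d(x)$. Then $T$ is a factor of a $B$-Gaussian system.
\end{theorem}

Until this is proved, $T$ is such a system, acting on $(Y,\nu)$. It is in particular a $B$-system.

\begin{definition}
Let $\cN$ be the set of $f\in L^2(Y,\nu)$ such that
$$
\int f(y)\overline{F(x)}\,d\lambda(y,x)=0
$$
for every $B$-Gaussian system $X$, every joining $\lambda$ of $Y$ with $X$, and every $F\in L^2(X)$.
\end{definition}

This is a closed subspace that reduces $U_T$. It is orthogonal to all functions measurable with respect to the $B$-Gaussian factor of $T$, including the constants.

\begin{lemma}\label{l.assemble}
If $\cN=\{0\}$, then $T$ is a factor of a $B$-Gaussian system.
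\end{lemma}

\begin{proof}
By separability there are joinings $\lambda_j$ of $Y$ with $B$-Gaussian systems $X_j$, and bounded functions $F_j$ on $X_j$, such that the functions $\varphi_j=\mathbb E_{\lambda_j}(F_j\mid Y)$, $j\in\N$, span a dense subspace of $L^2(Y)$. Take infinitely many copies of each $\lambda_j$, and join all of them relatively independently over $Y$. This gives an invariant measure on $Y\times\prod_{j,r}X_j$. By the strong law of large numbers, applied conditionally on $y$,
$$
\varphi_j(y)=\lim_{R\to\infty}\frac1R\sum_{r=1}^RF_j(x_{j,r})\qquad\text{for all }j
$$
almost everywhere. Choose an ergodic component that has the same marginals and in which this still holds. The $\varphi_j$ generate the $\sigma$-algebra of $Y$, so $Y$ is a factor of an ergodic joining of the copies of the $X_j$. Now apply Lemma \ref{l.joining}.
\end{proof}

We next show that $\cN$ produces many orthogonal subspaces. Let $n\geq2$, $\varepsilon\in\{\pm1\}^n$ and $[k]=\{1,\dots,k\}$. Suppose that we are given pairwise disjoint clopen sets $D_{i,l}\subseteq B$ for $i\in[n]$ and $l\in[k]$. For $a\in[k]^n$, let $D_a=\bigcup_iD_{i,a_i}$, and let $\cN_a$ be the spectral subspace of $U_T|\cN$ for the set $\iota_\varepsilon(\prod_iD_{i,a_i})$. By Lemma \ref{l.local}(b), $\cN_a\subseteq L^2(\cF_{D_a})$.

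A \emph{matching} is a set $P\subseteq[k]^n$ of $k$ tuples, any two of which differ in every coordinate. The sets $D_a$, $a\in P$, are then disjoint. By Lemma \ref{l.local}(c), the products $\prod_{a\in P}f_a$ with $f_a\in\cN_a$ lie in $L^2(Y)$. Their closed span $\cN_P$ reduces $U_T$ and is equivariantly isomorphic to $\bigotimes_{a\in P}\cN_a$.

We say that a matching $P'$ is \emph{close to} $P$ if every $a\in P$ agrees with some member of $P'$ in at least two coordinates.

\begin{lemma}\label{l.orth}
If $P'$ is not close to $P$, then $\cN_P\perp\cN_{P'}$.
\end{lemma}

\begin{proof}
Choose $a\in P$ that agrees with each member of $P'$ in at most one coordinate, and put $D=D_a$. For $i\in[n]$, let $b^i$ be the member of $P'$ with $b^i_i=a_i$. These $n$ tuples are distinct, and $D_{b^i}\cap D=D_{i,a_i}$. For every other $c\in P\cup P'$ with $c\neq a$, the set $D_c$ is disjoint from $D$. So the products that span $\cN_P$ and $\cN_{P'}$ have the form
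$$
fh\qquad\text{and}\qquad f_1\cdots f_nh',
$$
where $f\in\cN_a$, $f_i\in\cN_{b^i}$, and $h,h'$ are $T_D$-invariant. By Lemma \ref{l.local}(a), the spectral measure of $f_i$ with respect to $T_D$ is concentrated on $B^{\varepsilon_i}$.

Let $\nu=\int\nu_t\,dt$ be the ergodic decomposition for $T_D$. For almost every $t$, the system $(Y,\nu_t,T_D)$ has the following two properties.

First, by Lemma \ref{l.local}(d) applied to $T_D$, each $f_i$ lies in $L^2(\nu_t)$ and has a continuous spectral measure concentrated on $B^{\varepsilon_i}$. So the $f_i$ are Gaussian variables in the $B$-Gaussian factor $X_t$ of this system, and $F=f_1\cdots f_n\in L^2(X_t)$.

Second, let $Y_D$ be the factor of $(Y,\nu,T)$ given by $\cF_D$. The $\sigma$-algebra $\cF_D$ is independent of the $T_D$-invariant $\sigma$-algebra $\cF_{B\setminus D}$, so $\nu_t$ and $\nu$ have the same image on $Y_D$. Since $T_D=T$ on $\cF_D$, the system $Y_D$ is a factor of $(Y,\nu_t,T_D)$.

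Thus $\nu_t$ induces a joining of $Y_D$ with $X_t$. Extend it to a joining of $(Y,\nu,T)$ with $X_t$, relatively independently over $Y_D$. As $f\in\cN$ is $\cF_D$-measurable, we get $\int f\overline F\,d\nu_t=0$. The functions $h$ and $h'$ are constant $\nu_t$-almost everywhere, and $fh\overline{Fh'}\in L^1(\nu)$. Integration over $t$ gives $\langle fh,Fh'\rangle=0$.
\end{proof}

\begin{lemma}\label{l.matchings}
If $k=n^2m$, then there are matchings $P_1,\dots,P_r$ with $r\geq m!/n^2$ such that $P_j$ is not close to $P_i$ whenever $i<j$.
\end{lemma}

\begin{proof}
For $i\neq j$, a matching $P$ defines a permutation $P_{ij}:a_i\mapsto a_j$ of $[k]$, where $a$ runs over $P$. If $P'$ is close to $P$, then by the pigeonhole principle there are $i\neq j$ such that $P_{ij}$ and $P'_{ij}$ agree on at least $m$ points. When $P'$ is chosen uniformly at random, $P'_{ij}$ is a uniformly random permutation. So the proportion of matchings that are close to $P$ is at most
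$$
n^2\binom km\frac{(k-m)!}{k!}=\frac{n^2}{m!}.
$$
Now choose matchings one at a time, discarding at each step those that are close to the one just chosen.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.growth}]
By Lemma \ref{l.assemble} it suffices to show that $\cN=\{0\}$, so suppose otherwise. The maximal spectral type of $U_T|\cN$ is absolutely continuous with respect to $\tilde\sigma$ and has no atom at $1$. Hence there are $n\geq1$, $\varepsilon\in\{\pm1\}^n$ and a Borel set $Q\subseteq B^n$ of positive measure such that this type dominates $(\iota_\varepsilon)_*(\sigma^n|Q)$. We have $n\geq2$, because $\cN$ is orthogonal to $H(T)$ and $\overline{H(T)}$. After shrinking $Q$, there is a constant $d_0$ with $d(x_i)\leq d_0$ for all $x\in Q$ and $i\in[n]$.

Let $k=n^2m$, with $m$ to be chosen below. Consider the arrays $(x_{i,l})\in B^{[n]\times[k]}$ such that
$$
(x_{1,a_1},\dots,x_{n,a_n})\in Q\qquad\text{for all }a\in[k]^n.
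$$
Jensen's inequality, applied once for each $i\in[n]$, shows that these arrays form a set of $\sigma^{nk}$-measure at least $\sigma^n(Q)^{k^n}>0$. Almost every array has distinct entries, and $B$ has only countably many clopen sets. So we can find pairwise disjoint clopen sets $D_{i,l}$ such that the set $Q^*$ of these arrays lying in $\prod_{i,l}D_{i,l}$ has positive measure. Let $\eta$ be the image of $\sigma^{nk}|Q^*$ under $(x_{i,l})\mapsto\prod_{i,l}x_{i,l}^{\varepsilon_i}$.

Form the spaces $\cN_a$ and $\cN_P$ from these clopen sets. The maximal spectral type of $\cN_a$ dominates the image under $\iota_\varepsilon$ of $\sigma^n$ restricted to $Q\cap\prod_iD_{i,a_i}$. The spectral measure of a tensor product of vectors is the convolution of their spectral measures. It follows that, for every matching $P$, the maximal spectral type of $\cN_P$ dominates $\eta$.

By Lemmas \ref{l.orth} and \ref{l.matchings}, at least $m!/n^2$ of the spaces $\cN_P$ are pairwise orthogonal. So the multiplicity of $U_T$ is at least $m!/n^2$ almost everywhere with respect to $\eta$. By hypothesis it is at most $d_0^{nk}=d_0^{n^3m}$ there. For large $m$ this is a contradiction.
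\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
(a) Suppose that $s\in\Sigma$ has $m_j$ points with sign $+1$ and $n_j$ points with sign $-1$ in $B_j$, for each $j$. By Lemma \ref{l.mult}, the multiplicity of $T_\bK$ at almost every such $s$ is
\begin{equation}\label{e.moment}
\int_K\prod_j\bigl(\tr V_j(k)\bigr)^{m_j}\bigl(\overline{\tr V_j(k)}\bigr)^{n_j}\,dk.
\end{equation}
Each such pattern has positive $\tilde\sigma$-measure. The numbers \eqref{e.moment} are the moments of the law of $\bK$, and they determine it because each coordinate is bounded. Therefore $T_\bK$ and $T_{\bK'}$ are spectrally isomorphic if and only if $\bK$ and $\bK'$ have the same law.

It remains to show that any system $T$ spectrally isomorphic to $T_\bK$ is isomorphic to some $T_{\bK'}$. Such a $T$ is ergodic, and it satisfies the hypothesis of Theorem \ref{t.growth} with $d=\dim V_j$ on $B_j$. By that theorem and Lemma \ref{l.factor}, we may assume that $T=T(A',K')$. Let $\rho$, $m_\alpha$ and $V_x'$ be attached to $(A',K')$ as in \S2.3.

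We compare the two spectra on the points $xy^{-1}$ with $x\neq y$, where the multiplicity of $T$ is $\sum_\alpha m_\alpha(x)m_\alpha(y)$. For $\rho$-almost every $x$ there is an $\alpha$ with $m_\alpha(x)>0$ and $\rho(\{m_\alpha>0\})>0$. So the spectral type of $T$ on these points, viewed as a measure class on $B\times B$, has first marginal equivalent to $\rho$. For $T_\bK$ the marginal is equivalent to $\sigma$, for the same reason. Hence we may take $\rho=\sigma$, and then
$$
\sum_\alpha m_\alpha(x)m_\alpha(y)=c_j\qquad\text{for almost all }(x,y)\in B_j\times B_j,
$$
where $c_j=\dim\Hom_K(V_j,V_j)<\infty$. In particular, each $m_\alpha$ is integrable on $B_j$. If $\varphi$ is a bounded real function on $B_j$ with mean zero, integration against $\varphi(x)\varphi(y)$ gives
$$
\sum_\alpha\Bigl(\int_{B_j}m_\alpha\varphi\,d\sigma\Bigr)^2=0.
$$
So each $m_\alpha$ is almost everywhere constant on $B_j$, and the squares of these constants add up to $c_j$. Thus, almost everywhere on $B_j$, $V_x'$ is a single non-zero finite dimensional representation $V_j'$. This identifies the space of $A'$ with $\bigoplus_jV_j'\otimes L^2(B_j,\sigma)$. Since $K'$ acts faithfully on that space, $\bK'=(K',(V_j'))$ is a marked group, and $T$ is isomorphic to $T_{\bK'}$.

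(b) If $T_\bK$ and $T_{\bK'}$ are isomorphic, then the unitary $W$ of Lemma \ref{l.iso} defines an isomorphism $\theta:k\mapsto WkW^*$ from $K$ onto $K'$. As $W$ intertwines $A$ and $A'$, the functions $m_\alpha$ correspond under $\theta$. This says that $V_j'\circ\theta\simeq V_j$ for all $j$. The converse is clear.
\end{proof}

We now construct a law that belongs to exactly $q$ marked groups, where $1\leq q\leq\aleph_0$. The construction uses the classical coordinatization of the Fano plane.

Let $E$ be the compact group of all sequences $(x_i)_{0\leq i<q}$ with entries in $\F_2$, and put $E_m=\{x:x_i=0\text{ for }i<m\}$. Below, $m$ ranges over the integers with $1\leq m\leq q$, and $a,b,c$ range over the non-zero vectors of $\F_2^3$. Let
$$
K=E^3,\qquad K_m=E_m^3,\qquad\phi_a(x,y,z)=a_1x+a_2y+a_3z.
$$
For $u,v\in E\setminus E_1$ consider the open subgroups
$$
N_{a,m}=\phi_a^{-1}(E_m),\qquad L_m=K_m+\langle(u,0,0)\rangle,\qquad M_m=K_m+\langle(0,v,0)\rangle.
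$$
Enumerate them as $(G_j)_{j\in\N}$, with repetitions if $q$ is finite, in an order that does not depend on $u$ and $v$.

\begin{definition}
$\bK(u,v)$ is the group $K$ marked by the permutation representations $V_j=\ell^2(K/G_j)$.
\end{definition}

The trace of $V_j$ is $[K:G_j]1_{G_j}$. So the law of $\bK(u,v)$ carries the same information as the indices of the finite intersections of the $G_j$.

Call a continuous automorphism of $E$ \emph{triangular} if it maps each $E_m$ onto itself. If $e_i\in E_i\setminus E_{i+1}$ for $0\leq i<q$, then $x\mapsto\sum_ix_ie_i$ is triangular. In particular, the triangular automorphisms act transitively on $E\setminus E_1$.

\begin{lemma}\label{l.law}
The law of $\bK(u,v)$ does not depend on $u$ and $v$.
\end{lemma}

\begin{proof}
Consider a finite intersection of the $G_j$. If it involves no $M_m$, its index is independent of $u$, since $g\times g\times g$ preserves all $N_{a,m}$ for triangular $g$. The same argument applies if it involves no $L_m$. Finally, looking at the coordinates $x_0$ and $y_0$ shows that $L_m\cap M_{m'}=K_m\cap K_{m'}$. So if both kinds occur, each $L_m$ and $M_m$ can be replaced by $K_m$ without changing the intersection.
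\end{proof}

\begin{lemma}\label{l.fano}
Every marked group with this law is isomorphic to some $\bK(u,v)$.
\end{lemma}

\begin{proof}
Let $(K',(V_j'))$ have this law. The trace of $V_j'$ is continuous, so it takes only the values $0$ and $[K:G_j]$. The latter is then the dimension of $V_j'$, and it is attained exactly on the kernel $G_j'$. Thus $G_j'$ is an open normal subgroup of index $[K:G_j]$, and $V_j'\simeq\ell^2(K'/G_j')$. Finite intersections of the $G_j'$ have the same indices as the corresponding intersections of the $G_j$, so they also satisfy the same inclusions. We denote the $G_j'$ by $N'_{a,m}$, $L'_m$ and $M'_m$, and put $N_a'=\bigcap_mN'_{a,m}$.

For $a\neq b$ we have $N'_{a,m}\cap N'_{b,m}\subseteq N'_{a+b,m}$, and hence
\begin{equation}\label{e.line}
N_a'\cap N_b'\subseteq N'_{a+b}.
\end{equation}
Let $a,b,c$ be a basis. Then $N'_{a,m}\cap N'_{b,m}\cap N'_{c,m}$ has index $2^{3m}$, while each of the three subgroups has index $2^m$. These intersections decrease with $m$, and each $G_j'$ contains one of them, so they intersect trivially. By compactness,
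\begin{equation}\label{e.basis}
K'\to K'/N_a'\times K'/N_b'\times K'/N_c'\quad\text{is an isomorphism.}
\end{equation}

Use the standard basis to write $K'=C_1\times C_2\times C_3$. By \eqref{e.line}, $N'_{110}=J\times C_3$ for a closed normal subgroup $J$ of $C_1\times C_2$. By \eqref{e.basis} for the bases $100,110,001$ and $010,110,001$, the group $J$ is the graph of an isomorphism $C_1\to C_2$. Since $J$ is normalized by $C_1$, the group $C_1$ is abelian. The same argument applies to $N'_{101}$. So we may write $K'=C^3$ with $C$ abelian, in such a way that
$$
N'_{110}=\{x+y=0\},\qquad N'_{101}=\{x+z=0\}.
$$

By \eqref{e.line}, $N'_{111}$ contains all $(x,-x,0)$ and $(x,0,-x)$. By \eqref{e.basis} it meets $C\times0\times0$ trivially, so $N'_{111}=\{x+y+z=0\}$. In the same way, $N'_{011}$ contains all $(x,0,0)$ and $(0,y,-y)$ and meets $0\times C\times0$ trivially, so $N'_{011}=\{y+z=0\}$. But $(x,-x,-x)\in N'_{110}\cap N'_{101}\subseteq N'_{011}$, so $2x=0$ for all $x\in C$. Thus $C$ is a vector space over $\F_2$, and $N_a'=\ker\phi_a$ for all $a$.

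It follows that $N'_{a,m}=\phi_a^{-1}(E_{a,m})$ for an open subgroup $E_{a,m}\leq C$ of index $2^m$. For $a\neq b$, the map $(\phi_a,\phi_b)$ is onto $C^2$, so $E_{a,m}+E_{b,m}\subseteq E_{a+b,m}$. The indices are equal, so $E_{a,m}$ does not depend on $a$. These subgroups decrease to $0$. Choosing a basis of the dual of $C$ adapted to their annihilators, we may assume that $C=E$ and $N'_{a,m}=N_{a,m}$.

Finally, $K_m\subseteq L_m'\subseteq N_{010,m}\cap N_{001,m}$, with $[L_m':K_m]=2$ and $L_m'\cap K_1=K_m$. So $L_m'=K_m+\langle(u_m,0,0)\rangle$ for some $u_m\notin E_1$. The groups $L_m'$ decrease, so the cosets $u_m+E_m$ decrease, and we can replace all $u_m$ by a common element $u$. The same argument applied to $M_m'$ gives $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $T=T_{\bK(u,v)}$ for any $u,v$. By Theorem \ref{main2} and Lemmas \ref{l.law} and \ref{l.fano}, $\mathfrak n(T)$ is the number of isomorphism types among the $\bK(u,v)$.

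An isomorphism from $\bK(u,v)$ to $\bK(u',v')$ is an automorphism of $K$ that matches the subgroups $G_j$. It preserves each $N_{a,m}$, and hence each $\ker\phi_a$. So it has the form $g\times g\times g$ with $g$ triangular. It matches the $L_m$ and the $M_m$ exactly when $gu=u'$ and $gv=v'$.

We must therefore count the orbits of the triangular automorphisms on the pairs $(u,w)$, where $u\notin E_1$ and $w=u+v\in E_1$. The pairs with $w=0$ form one orbit. For each $i$ with $1\leq i<q$, the pairs with $w\in E_i\setminus E_{i+1}$ form one orbit, because we can take $e_0=u$ and $e_i=w$ in the description of triangular maps above. There are $q$ orbits in all.
\end{proof}

\begin{remark}
Theorem \ref{main1} and the Bernoulli shifts account for all values of $\mathfrak n(T)$ that one expects. Indeed, let $(X,\mu)$ be non-atomic. A spectral class is a Borel subset of $\Aut(X,\mu)$, for instance by \cite{ht}, and isomorphism is an analytic equivalence relation on it. By Burgess's theorem \cite{burgess}, it has either at most $\aleph_1$ classes or perfectly many. So the only other conceivable value is $\aleph_1<2^{\aleph_0}$, and this would refute the topological Vaught conjecture for $\Aut(X,\mu)$.
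\end{remark}

\begin{remark}
Theorem \ref{main2} also gives examples on the positive side.

\begin{corollary}
If all the representations $V_j$ are one-dimensional, then $T_\bK$ is spectrally determined. In particular, this holds for the even factor of the Gaussian system defined by multiplication by $z$ on $L^2(B,\sigma)$.
\end{corollary}

\begin{proof}
The traces embed $K$ in $\T^\N$, and the image is the support of the law of $\bK$. A marked group with the same law also has one-dimensional representations and the same image, so it is isomorphic to $\bK$. For the even factor, take $K=\{\pm1\}$ and let every $V_j$ be the sign representation.
\end{proof}
\end{remark}

\end{document}
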